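\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sT}{\mathsf{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Uniqueness of singular tangent flows]{Uniqueness of singular tangent flows for the mean curvature flow of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

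\begin{abstract}
Consider a mean curvature flow of closed immersed surfaces in any codimension. We show that if one tangent flow at a point of the first singular time is compact or asymptotically conical, then it is the only tangent flow there. It may have branch points, self-intersections and compact components of any multiplicity. In particular, neck pinches modelled on transverse planes have unique tangent flows without any Lagrangian hypothesis. The proof rests on a gradient inequality for the Gaussian area which holds through all degenerations of surfaces of bounded topology.
\end{abstract}

\maketitle

\section{Introduction}

Singularities of mean curvature flow are studied through their tangent flows, which are self-similar by Huisken's monotonicity formula~\cite{Hui}. Tangent flows are limits along subsequences, and a basic question is whether the limit depends on the subsequence. Uniqueness was proved by Schulze~\cite{Sch} for compact tangent flows, by Colding--Minicozzi~\cite{CM} for cylinders, and by Chodosh--Schulze~\cite{CS} and Lee--Zhao~\cite{LZ} in the asymptotically conical case. For embedded surfaces in $\RR^3$, the preprint~\cite{OAI1} builds on Bamler--Kleiner~\cite{BK} to prove it at every point of the first singular time. In all of these results the tangent flow is smooth and has multiplicity one, so that the flow is locally a graph over it.

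For immersed surfaces, and in higher codimension, tangent flows can be singular. Their time slices are branched surfaces with multiplicities, see Ilmanen~\cite{Ilm} and also~\cite{Imm}. For zero Maslov Lagrangian surfaces, the setting of the conjectures of Thomas--Yau~\cite{TY} and Joyce~\cite{Joy}, Neves showed that they are always unions of planes~\cite{Nev1} and that singularities do form~\cite{Nev2}. The first uniqueness theorem for a singular tangent flow is due to Lotay--Schulze--Sz\'ekelyhidi~\cite{LSS}. It concerns two transverse planes in a rational, zero Maslov Lagrangian flow, and its authors note that the method is confined to the Lagrangian setting. Li--Sz\'ekelyhidi~\cite{LS} extended it to further special Lagrangian cones, and Chang--Qiu--Zhang~\cite{CQZ} treat two planes with different angles. The non-Lagrangian results that we know of concern multiplicity one minimal cones with smooth link, assuming either a mean curvature bound~\cite{Sto} or codimension one and conditions on the cone~\cite{FH}.

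Our main result is that, for surfaces, singularities of the tangent flow in a bounded region are never an obstacle to uniqueness.

\begin{thm}\label{thm:main}
Let $\cM(t)$, $t\in[0,T)$, be a smooth mean curvature flow of a closed immersed surface in $\RR^N$ or in a compact Riemannian manifold. Suppose that one tangent flow at $(x_0,T)$ is compact or asymptotically conical. Then it is the only tangent flow at $(x_0,T)$, and the rescaled flow has finite length in the Gaussian $L^2$ metric.
\end{thm}

Being asymptotically conical is a condition near infinity only, see Definition~\ref{dfn:AC}. In particular \emph{every} compact tangent flow is unique, whatever its singularities and multiplicities. So is every union of multiplicity one planes which meet pairwise only at the origin. This contains the uniqueness theorem of~\cite{LSS}, with the Lagrangian, zero Maslov, rationality and Calabi--Yau hypotheses all removed. The theorem does not cover cylindrical ends, or ends which have multiplicity or cross one another, and it gives no rate of convergence.

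As in \cite{CS,LSS}, uniqueness determines the structure of the flow at the singular time.

\begin{thm}\label{thm:final}
Let $\cM$ be a flow in $\RR^N$ as in Theorem~\ref{thm:main}, and let $\mathcal C$ be the asymptotic cone of the tangent flow. On a punctured neighbourhood of $x_0$, $\cM(t)$ converges smoothly as $t\to T$ to a surface $\cM(T)$ whose unique tangent cone at $x_0$ is $\mathcal C$. If $\mathcal C$ is a union of planes, then near $x_0$ the closure of $\cM(T)$ is a union of $C^1$ discs. If this happens at every singular point, then the flow can be restarted from a closed $C^1$-immersed surface.
\end{thm}

Both theorems follow from a gradient inequality for the Gaussian area $F$. We call a concave, increasing $C^1$ function $\Psi$ on $(0,\infty)$ with $\Psi(0+)=0$ a \emph{gauge}. For closed surfaces the inequality is as follows, and Theorem~\ref{thm:KL} gives the version with ends.

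\begin{thm}\label{thm:closed}
Given $R,g,\Theta$ there are $\eta>0$ and a gauge $\Psi$ with the following property. If $M\subset B_R$ is a closed immersed surface with Betti numbers at most $g$, and $\Theta<F(M)<\Theta+\eta$, then
$$\Psi'\big(F(M)-\Theta\big)\Big(\int_M\big|\mathbf H+\tfrac12x^\perp\big|^2e^{-|x|^2/4}\Big)^{1/2}\ge1.$$
\end{thm}

In contrast to the \L ojasiewicz--Simon inequality~\cite{Sim}, here $M$ is not assumed to be close to a smooth critical point. For harmonic maps, inequalities near special bubble trees are known, see for instance~\cite{MRS,RWW}, and see~\cite{Loc} for related work on energy levels.

\subsection{Outline}
We parametrize the surfaces conformally, so that they become almost harmonic maps for the metric $e^{-|x|^2/4}\delta$. Branch points and multiplicities are then harmless. The only degeneration left is that the domain develops long necks, of lengths proportional to parameters $L_1,\dots,L_m$. Following Simon~\cite{Sim}, we reduce $F$ to a function of finitely many variables, among them the $L_j$.

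The difficulty is that the reduced function is not known to be analytic at $L_j=\infty$ in any coordinates. It has an expansion in $e^{-L_j}$ and $L_j$, but there is no reason for this to converge. The situation resembles that of the Dulac map of a resonant saddle~\cite{Ily}. In Section~\ref{sec:adm} we introduce a class of \emph{admissible} functions, whose expansions have Gevrey bounds. In Section~\ref{sec:def} we show that they are definable in an o-minimal structure, so that Kurdyka's inequality~\cite{Kur} applies to them.

O-minimality of non-resonant Dulac maps is due to Kaiser--Rolin--Speissegger~\cite{KRS}. The strategy of proving finiteness of isolated solutions through expansions on nested complex domains also appears in the work~\cite{OAI2} on limit cycles. Our argument adjoins one variable at a time, as in the theory of valued fields with analytic structure~\cite{DMM,CL}. It concludes with a criterion of Lion~\cite{Lion}.

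In Section~\ref{sec:necks} we show that harmonic maps on a neck depend admissibly on its length. The key point is that going once around the neck in the imaginary direction changes the solution by an exponentially small amount. Section~\ref{sec:ends} deals with the conical ends, and Section~\ref{sec:degen} with compactness. The gradient inequality is proved in Section~\ref{sec:KL} and applied to the flow in Section~\ref{sec:flow}. Section~\ref{sec:riem} treats a Riemannian ambient space.

\section{Preliminaries}\label{sec:prelim}

\subsection{The rescaled flow}
Until Section~\ref{sec:riem} we work in $\RR^N$, and we move the singular point to $(0,0)$. Surfaces are immersed, and areas are counted with multiplicity. Let $\rho=e^{-|x|^2/4}$, let $\mu_M$ be the area measure of $M$ weighted by $\rho$, and put
$$F(M)=\mu_M(\RR^N),\qquad \phi=\mathbf H+\tfrac12x^\perp,\qquad \epsilon(M)=\|\phi\|_{L^2(\mu_M)}.$$
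The rescaled flow $M_\tau=e^{\tau/2}\cM(-e^{-\tau})$ has normal velocity $\phi$. Writing $\mu_\tau=\mu_{M_\tau}$, we have
$$\frac d{d\tau}\int\varphi\,d\mu_\tau=\int\big(D\varphi\cdot\phi-\varphi|\phi|^2\big)\,d\mu_\tau .$$
Thus $F(M_\tau)$ decreases to a limit $\Theta$. The area ratios are uniformly bounded, by the monotonicity formula. Let $\dist$ be the bounded Lipschitz distance between measures, and let $G(\tau)=F(M_\tau)-\Theta+e^{-\tau}$. Then, with $\epsilon=\epsilon(M_\tau)$,
\begin{equation}\label{eq:basic}
0<G\to0,\qquad -G'\ge\tfrac12\epsilon^2,\qquad \dist(\mu_{\tau_1},\mu_{\tau_2})\le C\int_{\tau_1}^{\tau_2}(\epsilon+\epsilon^2+e^{-\tau/2})\,d\tau .
\end{equation}
A tangent flow has the form $\sqrt{-t}\,S$, where $S$ is an integral varifold and $\mu_S=\lim\mu_{\tau_k}$ for some $\tau_k\to\infty$. It is unique if $\mu_\tau\to\mu_S$.

\subsection{Conical ends}
\begin{definition}\label{dfn:AC}
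The tangent flow $\sqrt{-t}\,S$ is \emph{asymptotically conical} if, as $t\nearrow0$, it converges smoothly and with multiplicity one, on compact subsets of $\RR^N\setminus\{0\}$, to the cone $\mathcal C$ over a closed embedded curve in $S^{N-1}$. The curve may be disconnected. Compact tangent flows are included as the case $\mathcal C=\emptyset$.
\end{definition}

Away from the origin $\mathcal C$ is a time slice of a smooth mean curvature flow, so it is real analytic. Parametrize a component of its link by arclength $\vartheta$, and choose an analytic orthonormal normal frame in $S^{N-1}$. This gives analytic coordinates $(s,\vartheta,w)$ near that component of $\mathcal C$, where $|x|=e^s$ and $w\in\RR^{N-2}$. For large $s$, the corresponding end of $S$ is a graph $w=w_S(s,\vartheta)$. The function $w_S$ is a smooth function of $(t,\vartheta)=(-e^{-2s},\vartheta)$ up to $t=0$, where it vanishes. Hence $w_S$ and all its derivatives are $O(e^{-2s})$.

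\subsection{The gradient inequality}
Fix a finite list of such ends, which may be empty or contain repetitions. Fix a large $s_0$ and put $R_0=e^{s_0}$. Let $\mathcal S(\eta)$ be the set of oriented, properly immersed surfaces $M$ whose part in $\{s\ge s_0-2\}$ consists of one graph $w_M$ for each end in the list, with
$$|D^j(w_M-w_S)|\le\eta\qquad\text{for } 0\le j\le1/\eta .$$
The part of $M$ in $\bar B_{R_0}$ is its \emph{core}.

\begin{thm}\label{thm:KL}
Let $s_0$ be sufficiently large, depending on the ends. Given $g$ and $\Theta$, there are $\eta>0$ and a gauge $\Psi$ such that
$$\Psi'\big(F(M)-\Theta\big)\,\epsilon(M)\ge1$$
for every $M\in\mathcal S(\eta)$ with $\Theta<F(M)<\Theta+\eta$ whose core has Betti numbers at most $g$.
\end{thm}

Theorem~\ref{thm:closed} is the case of no ends, applied to the orientation double cover.

\section{Admissible functions}\label{sec:adm}

\subsection{Gevrey expansions}
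Let $X$ be a real function, bounded below, on some set. Let $\fm=(\fm_1,\dots,\fm_k)$ be functions with $|\fm|\le Ce^{-cX}$. We call a function \emph{negligible} if it is $O(\exp(-e^{cX}))$ for some $c>0$. For bounded functions $f$ and $f_\nu$, $\nu\in\mathbb N^k$, with values in a Banach space, we write $f\simeq\sum f_\nu\fm^\nu$ if
\begin{equation}\label{eq:gevrey}
\sup|f_\nu|\le(|\nu|+2)^{C(|\nu|+1)}
\end{equation}
and $f-\sum_{|\nu|<e^{cX}}f_\nu\fm^\nu$ is negligible for all small $c>0$. By \eqref{eq:gevrey}, any two such truncations differ negligibly.

These expansions can be multiplied, composed, and used to solve holomorphic contraction equations. Indeed, by \eqref{eq:gevrey} the polynomial $f^{[n]}(T)=\sum_{|\nu|<n}f_\nu T^\nu$ is within $1/n$ of $f_0$ on the polydisc $|T|\le n^{-C'}$. Applying the operation to these polynomials gives a uniformly bounded holomorphic function on that polydisc. Its Taylor coefficients of order less than $n$ are those of the formal result, so the latter satisfies \eqref{eq:gevrey} by Cauchy's inequalities. Now take $T=\fm$ and $n=\lceil e^{cX}\rceil$ with $c$ small. This function then differs negligibly from its Taylor polynomial. Since the operation is Lipschitz, it also differs negligibly from the true result.

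Let $\bS_R=\{L\in\CC:\re L>R,\ |\im L|<\re L\}$, and let $B$ be an open set in a complex Banach space.

\begin{definition}
A bounded holomorphic map $f(x,L)$ from $B\times\bS_R^m$ to a Banach space is \emph{admissible} if for every non-empty $J\subset\{1,\dots,m\}$ we have
$$f\simeq\sum_\nu f_\nu\big(x,(L_j)_{j\notin J}\big)\,\fm^\nu,\qquad \fm=(L_j^ie^{-L_j})_{j\in J,\ 0\le i\le15},\qquad X=\min_{j\in J}\re L_j,$$
where the $f_\nu$ are admissible on $B\times\bS_R^{m-|J|}$. For $m=0$ there is no condition.
\end{definition}

Taking $J=\{j\}$ and using Cauchy's estimate, we see that at real points with $L_j>R+1$,
\begin{equation}\label{eq:dL}
|\partial_{L_j}f|\le Ce^{-L_j/2}.
\end{equation}

\begin{lemma}\label{lem:closure}
Let $B'\subset B$ have positive distance from the complement of $B$.
\begin{enumerate}
\item Bounded multilinear expressions in admissible maps are admissible. If $f$ is admissible on $B$, then $D_xf$ is admissible on $B'$.
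\item If $f$ is admissible on $B$, and $g$ is admissible with values in $B'$, then $f(g,L)$ is admissible.
\item Suppose $\Phi(y,x,L)$ is admissible for $|y|<3r$, with $|\Phi|\le r/2$ and $|D_y\Phi|\le1/2$. Then the solution $y(x,L)$ of $y=\Phi(y,x,L)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove the three statements together by induction on $m$. The expansions exist by the discussion above. The leading coefficients $f_0,g_0,\Phi_0$ are limits as $L_j\to\infty$ for $j\in J$, so they inherit the hypotheses. Each coefficient of the result is a finite sum of multilinear expressions in the given coefficients and their derivatives, evaluated at $g_0$ or at the fixed point of $\Phi_0$, and in $(I-D_y\Phi_0)^{-1}$. These are admissible by induction.
\end{proof}

\subsection{A criterion for admissibility}
Let $\sT$ denote the shift $L\mapsto L+2\pi i$.

\begin{lemma}\label{lem:diff}
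Let $R$ be large. Suppose that $f(x,L)$ is bounded and holomorphic for $x\in B$, $\re L>R$, $|\im L|<e^{\re L/4}$, and that for all $M\ge1$
\begin{equation}\label{eq:diff}
|(\sT-1)^Mf|\le C\big(2Me^{-\re L/3}\big)^M
\end{equation}
whenever $\re L> R+20\log M$ and $|\im L|\le2\re L$. Then $f$ is admissible.
\end{lemma}

\begin{proof}
Put $t=e^{-L}$, fix $n\ge1$, and let $M=5(n+1)$. Consider the interpolation polynomial
$$g(L,\lambda)=\sum_{j<M}\binom{(\lambda-L)/2\pi i}{j}(\sT-1)^jf(L)=\sum_{j<M}g_j(L)\lambda^j .$$
We have $g(L,L)=f(L)$, and Pascal's rule gives
$$(\sT-1)g=\binom{(\lambda-L)/2\pi i-1}{M-1}(\sT-1)^Mf .$$
The coefficients in $\lambda$ of the $j$-th binomial are bounded by $(2+|L|)^j$. So in the region where \eqref{eq:diff} holds, $|g_j|\le C$ and $|(\sT-1)g_j|\le C|t|^{n+1}$.

View $g_j$ as a function on the disc $|t|<r=e^{-R-1}M^{-20}$, slit along the negative axis. Its jump across the slit is $O(|t|^{n+1})$. Expanding the kernel in Cauchy's formula to order $n$ gives
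$$\Big|g_j-\sum_{l<n}g_{jl}t^l\Big|\le C(|t|/r)^n,\qquad |g_{jl}|\le Cr^{-l},$$
for $|t|\le r/2$ and $|\im L|\le\pi/2$. Rotating the slit gives the same for $|\im L|\le\pi$, with the same coefficients by uniqueness of asymptotic expansions. Shifting by multiples of $2\pi i$ costs $C|L||t|^{n+1}$, so the estimate holds throughout the sector. Therefore
$$\Big|f-\sum_{l<n}P_l(L)t^l\Big|\le CM|L|^M(|t|/r)^n,\qquad P_l=\sum_{j<M}g_{jl}L^j .$$
The right side is negligible for $n=\lceil e^{c\re L}\rceil$ with $c$ small.

The $P_l$ do not depend on $n$, again by uniqueness, and $P_0$ is constant in $L$ because $f$ is bounded. Taking $n=l+1$ shows that $\deg P_l\le15l$, and that the coefficients of $P_l$ satisfy a bound of the form \eqref{eq:gevrey}. They are holomorphic in $x$ by Cauchy's formula. Finally, each $L^jt^l$ with $j\le15l$ is a product of $l$ of the functions $\fm_i$.
\end{proof}

\section{Definability}\label{sec:def}

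The goal of this section is the following.

\begin{thm}\label{thm:def}
Let $f$ be an admissible function on $B\times\bS_R^m$, with $B\subset\CC^n$, which is real at real points. Let $I\subset\RR^n$ be an open box with compact closure in $B$. Then the restriction of $f$ to $\Omega=I\times(R+1,\infty)^m$ is definable in an o-minimal expansion of the real field.
\end{thm}

We will use the following theorem of Lion~\cite{Lion}, which relies on Wilkie's theorem of the complement~\cite{Wil}; see also \cite[Section 7]{Tra}.

\begin{thm}[Lion]\label{thm:Lion}
For each $k$ let $\mathcal F_k$ be an algebra of real analytic functions on $\RR^k$ which contains the polynomials. Suppose that the family is stable under partial derivatives, composition with affine maps, and inversion of nowhere vanishing functions. Suppose also that for every $g\in(\mathcal F_k)^k$, each fibre of $g$ contains only finitely many points where $\det Dg\ne0$. Then the $\mathcal F_k$ generate an o-minimal structure.
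\end{thm}

To verify the last hypothesis we will show that any infinite sequence of solutions has a subsequence lying in a connected family of solutions.

\subsection{Charts}
Fix a non-principal ultrafilter on $\mathbb N$, and let ${}^*\RR\subset{}^*\CC$ be the ultrapowers. We write $a\prec b$ if $a/b$ is infinitesimal. We call $a$ and $b$ \emph{comparable} if $a/b$ and $b/a$ are bounded.

A \emph{chart} consists of the following data, subject to (A1)--(A3) below.
\begin{itemize}
\item A point $\mathbf q=(q_k)\in{}^*\RR^d$.
\item A filter base $\cU$ of connected, conjugation invariant open sets $U\subset\CC^d$. Each real part $U_\RR$ is connected and contains almost all the $q_k$.
\item For each open set $O\subset\CC^n$, $n\ge0$, an algebra $\cA(O)$. On each $O'\Subset O$, an element is the germ along $\cU$ of a bounded holomorphic function $f(q,x)$ on $U\times O'$, which converges uniformly along $\cU$ to a function $f_*(x)$.
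\end{itemize}
We write $\cA_n$ for the ring of germs at $0\in\CC^n$. Thus $\cA_0$ consists of functions of $q$ alone.

\smallskip\noindent\textbf{(A1)} The algebras contain the holomorphic functions of $x$. They are stable under holomorphic substitutions in $x$, under conjugation, under integration over a circle in one $x$-variable, and under inversion of $f$ when $f_*$ has no zeros.

\smallskip\noindent\textbf{(A2)} $\cA_0$ is a valuation ring with divisible value group, and its non-zero elements have no zeros on small $U$. Every non-zero $f\in\cA_n$ can be written as $cg$, with $c\in\cA_0$, $g\in\cA_n$ and $g_*\neq0$.

\smallskip
By Cauchy's formula and (A1), the algebras are stable under $x$-derivatives and under substitution of their own elements for $x$. For the same reason they are stable under Weierstrass preparation and division. So the fraction field $K$ of $\cA_0$ is Henselian, with residue field $\CC$ and divisible value group. Hence $K$ is algebraically closed, and the field $K_\RR$ of its real elements is real closed.

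Evaluation at $\mathbf q$ embeds $K$ in ${}^*\CC$. Under this embedding $\cA_0$ is the set of bounded elements of $K$, and infinitesimal elements tend to zero along $\cU$. Each element of $K_\RR$ has constant sign on small $U_\RR$.

The last axiom refers to a distinguished element $Z\ge0$ of $K_\RR$, which is also part of the chart.

\smallskip\noindent\textbf{(A3)} Let $Y\in K_\RR$ be positive and infinite, with $Z\prec Y$. Let $\mathcal B\subset K$ be finite, let $U\in\cU$, and let $g\not\equiv0$ be real analytic on $U_\RR$. Then there is a holomorphic map $\gamma$ from a sector $\{|\zeta|>R,\ |\arg\zeta|<\delta\}$ to $U$, real on the real axis, such that $g\circ\gamma\not\equiv0$ and, as $\zeta\to\infty$,
\begin{enumerate}
\item[(a)] $Y\circ\gamma(\zeta)/\zeta\to1$;
\item[(b)] $a\circ\gamma\to0$ for each infinitesimal $a\in\mathcal B$;
\item[(c)] $\zeta\,(\log a\circ\gamma)'$ is bounded for each $a\in\mathcal B\cap K_\RR$ which lies between two powers of $Y$.
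\end{enumerate}

\smallskip
The trivial chart has $d=0$, $K=\CC$ and $Z=0$. An \emph{extension} of a chart is a chart with possibly more coordinates, whose algebras contain the old ones. We now construct two kinds of extension.

\subsection{Adjoining an element}
\begin{lemma}\label{lem:adjoin}
Every $y\in{}^*\RR\setminus K$ belongs to the field of an extension with the same $Z$. The new value group is either the old one, or is generated over it by the rational powers of one element $|y-a|$, with $a\in K_\RR$.
\end{lemma}

\begin{proof}
There are two cases.

\emph{Case 1: for some $a\in K_\RR$, $y-a$ is not comparable to any element of $K$.} We take $w=\log|y-a|$ as a new coordinate. We consider all pairs $z=(c_1e^{w/l},c_2e^{-w/l})$, with $l\ge1$ an integer and $0\le c_i\in K_\RR$, which are infinitesimal at the distinguished point.

\emph{Case 2: there is no such $a$.} Then for each $a\in K_\RR$ there is $a'\in K_\RR$ with $y-a'\prec y-a$. We take $y$ as a new coordinate, and consider all infinitesimal $z=(y-a)/r$ with $a,r\in K_\RR$.

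In both cases any two such $z$ are polynomials over $\cA_0$ in a third. The new filter is generated by the sets $\{q\in U,\ |z|<\delta\}$. We let $\cA'(O)$ consist of the germs which on each $O'\Subset O$ have the form $f(q,z,x)$, with $f\in\cA(\{|z|<\delta\}\times O')$. Such a germ has limit $f_*(0,x)$, and (A1) is immediate.

We prove (A2) in Case 1. Since $z_1z_2\in\cA_0$, Cauchy's formula on the annulus $|z_1z_2|/\delta<|z_1|<\delta$ gives
$$f(z,x)=f_1(z_1,x)+z_2f_2(z_2,x),\qquad f_i\in\cA_{1+n}.$$
Write each non-zero $f_i$ as $cg$ using (A2). Taylor expand $g$ in $z_i$ up to the order of vanishing of $g_*$ in $z_i$, and apply (A2) to the lower coefficients. This expresses $f$ as a finite sum of terms $c_je^{jw/l}g_j$, with distinct integers $j$, with $c_j\in K$, and with $g_j\in\cA'_n$ having non-zero limits. No two non-zero factors $c_je^{jw/l}$ are comparable, and every bounded monomial of this form lies in $\cA'_0$. Factoring out the largest one gives the last statement of (A2). For $n=0$ we see that each non-zero element is a monomial times a unit, which gives the rest.

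In Case 2, first let $b\in K$. Choose $r\in K_\RR$ comparable to $y-b$, and $a\in K_\RR$ with $y-a\prec r$. Then $(y-b)/r=z+(a-b)/r$ is a unit. Since $K$ is algebraically closed, every non-zero polynomial in $y$ is an element of $K$ times a unit.

We now show that every non-zero $f(z,x)$ equals $cg$, with $c\in\cA_0$, $g\in\cA_n'$ and $g_*\ne0$. By (A2) we may assume $f_*\neq0$. We use induction on the order $p$ of $f_*$ in $z$, the case $p=0$ being clear. Choose a Taylor coefficient $f_\nu(z)$, with respect to $x$, whose limit has order exactly $p$, and let $P(z)$ be its Weierstrass polynomial. Divide $f=PQ+\tilde f$, where $\tilde f$ has degree less than $p$ in $z$. Then $\tilde f_\nu=0$, while $(Q_\nu)_*(0)\neq0$. By induction, either $\tilde f=0$ or $\tilde f=c'g'$ with $g'_*\ne0$. In the second case $g'_\nu=0$, so $Q_*(0,x)$ and $g'_*(x)$ are linearly independent. Since $P$ is an element $c''\in\cA_0$ times a unit, we finish by factoring out the larger of $c'$ and $c''$.

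It remains to prove (A3). If $K=\CC$, the new field consists of convergent Puiseux series in $e^w$ or in $e^{-w}$, and (A3) is clear. Otherwise, choose one $z$ in terms of which all the elements involved, and all their relevant bounded ratios, have the form $f(z)$ or $1/f(z)$. Choose $0<b\in K_\RR$ so that $z$ becomes an infinitesimal of $K$ on the sections
$$e^{w/l}=\lambda b\quad\text{(Case 1)},\qquad z=\lambda b\quad\text{(Case 2)},\qquad 1<\lambda<2.$$
Restriction to such a section takes $f(z)$ to an element of $\cA_0$ with the same limit. It preserves non-vanishing and signs, and hence the finitely many order relations in question. The sections sweep out an open set of real points, so $g$ does not vanish identically on one of them. We apply the old (A3) to the restrictions, and lift the resulting curve to this section.
\end{proof}

\subsection{Adjoining an exponential}
\begin{lemma}\label{lem:exp}
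Let $X\in K_\RR$ be positive and infinite. Suppose that $Z\prec X$, that $e^Z\in K$, and that each element of $K$ is bounded by a power of $Xe^Z$. Then there is an extension with distinguished element $X$ whose field contains $e^{\alpha X}$ for all real $\alpha$. Each element of this field is bounded by a power of $e^X$.
\end{lemma}

\begin{proof}
We keep the same coordinates. The new filter consists of the components $U'$ of the sets $\{q\in U:|\arg X|<\delta\}$ which contain $U_\RR$. By hypothesis, for $c\in K^\times$ we have $\log|c|=o(\re X)$ along the new filter.

Let $\cA'(O)$ consist of the germs which, on each $O'\Subset O$, satisfy
\begin{equation}\label{eq:newring}
f\simeq\sum f_\nu\fm^\nu\ \text{ with respect to }\re X,\qquad \fm_i=c_ie^{-\alpha_iX},\quad c_i\in K,\ \alpha_i>0 .
\end{equation}
Here we require that the $f_\nu\in\cA(O')$ are all holomorphic on the same set $U\times O'$, and satisfy \eqref{eq:gevrey} there. We have $f_*=(f_0)_*$, and (A1) follows from Section~\ref{sec:adm}.

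To prove (A2), let $O'$ be a ball. Collect the terms of \eqref{eq:newring} as $\sum_\alpha F_\alpha e^{-\alpha X}$. Each $F_\alpha$ is a finite $K$-linear combination of the $f_\nu$.

Suppose that every $F_\alpha$ is the zero germ. Then they all vanish on the connected set $U\times O'$. In the truncation at $|\nu|<n$, only terms with $|\nu|\ge cn$ then survive, so $f$ is negligible. If $f(\cdot,x)\not\equiv0$ for some $x$, apply (A3) with $Y=X$ and $g=f(\cdot,x)$. On a narrower sector $\gamma$ takes values in $U'$. There $f\circ\gamma$ is a non-zero holomorphic function of size $O(\exp(-e^{c|\zeta|}))$, contradicting the Phragm\'en--Lindel\"of principle. So $f=0$.

Otherwise, let $\alpha_0$ be the least exponent with $F_{\alpha_0}\ne0$. Write $F_{\alpha_0}=cg$, with $c\in K$, $g\in\cA_n$ and $g_*\ne0$. The set of $\nu$ with $\sum\nu_i\alpha_i>\alpha_0$ has finitely many minimal elements $\nu^j$. Add the functions $\fm^{\nu^j}/(ce^{-\alpha_0X})$ to the list of monomials. Then $f/(ce^{-\alpha_0X})$ has an expansion \eqref{eq:newring} with leading coefficient $g$. This proves (A2). It also shows that each non-zero element of the new field has the form
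$$a=c_ae^{\alpha_aX}\big(1+O(e^{-\delta\re X})\big),\qquad c_a\in K^\times,\ \alpha_a\in\RR,\ \delta>0 .$$

We prove (A3) for $Y\succ X$. In using the old (A3) we enlarge $\mathcal B$ by the relevant elements of $K$ and their ratios.

If $\alpha_Y=0$, apply the old (A3) to $c_Y$. By (c) we have $|\arg X\circ\gamma|\le C|\arg\zeta|$, so on a narrower sector $\gamma$ takes values in $U'$. Conditions (a) and (b) follow from the form of $a$. In (c) we must have $\alpha_a=0$, so (c) follows from the old (c) and Cauchy's estimate.

If $\alpha_Y>0$, apply the old (A3) to $X$. Along the resulting curve $\log|c_a|=o(|\zeta|)$, so on a narrower sector $(\log a\circ\gamma)'\to\alpha_a$. In particular $\log Y\circ\gamma$ is univalent far out in the sector, and its image contains a horizontal half-strip about the real axis. We may therefore use $Y$ itself as the parameter on a new sector. Then (a) and (b) hold, and the quantity in (c) tends to $\alpha_a/\alpha_Y$.
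\end{proof}

\subsection{Proof of Theorem~\ref{thm:def}}
Recall that a Nash map is one which is analytic and semialgebraic. Let $\mathcal F_k$ be generated by the Nash functions on $\RR^k$ and the functions $(\partial^\alpha f)\circ\mathbf n$, for Nash maps $\mathbf n:\RR^k\to\Omega$, allowing inversion of nowhere vanishing elements. Since $\Omega$ is Nash diffeomorphic to a Euclidean space, it suffices to verify the finiteness hypothesis of Theorem~\ref{thm:Lion}.

Suppose that some fibre contains infinitely many non-degenerate points. They define a point $\mathbf p\in{}^*\RR^k$. Let $L_i\in{}^*\RR$ be the values at $\mathbf p$ of all the $L$-arguments which occur in the equations. Their real span, modulo bounded elements, has a basis of positive infinite elements $X_1\prec\dots\prec X_r$.

Starting from the trivial chart, we do the following for $j=1,\dots,r$. If $X_j$ is at bounded distance from an element of $K_\RR$, we replace it by that element. Otherwise we adjoin it using Lemma~\ref{lem:adjoin}; in this case $1\le|X_j-a|\le X_j+|a|$ for all $a\in K_\RR$. Either way the hypotheses of Lemma~\ref{lem:exp} hold with $X=X_j$ and $Z=X_{j-1}$, where $X_0=0$, and we apply that lemma. Call the resulting algebras $\cA^{(j)}$.

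Each $L_i$ differs by a bounded amount from a linear combination $\Lambda_i$ of the $X_j$. Its \emph{level} is the largest $j$ which occurs, or $0$ if $\Lambda_i=0$. Let $O_i=\CC$ if the level is positive, and $O_i=\bS_R$ otherwise. We claim that if $h$ is admissible in variables of level at most $j$, then
$$h(x,\Lambda+x')\in\cA^{(j)}\big(B\times\textstyle\prod O_i\big).$$
This is clear for $j=0$. For the inductive step, use the expansion of $h$ in the set $J$ of variables of level $j$. The coefficients lie in $\cA^{(j-1)}$ by induction, and they are defined on a common domain. For $i\in J$, the quantity $\re\Lambda_i$ is comparable to $\re X_j$, and
$$(\Lambda_i+x_i')^le^{-\Lambda_i-x_i'}=\Big[\Big(\frac{\Lambda_i+x'_i}{X_j}\Big)^le^{-x'_i}\Big]\cdot X_j^le^{-\Lambda_i}.$$
The first factor belongs to the algebra to which Lemma~\ref{lem:exp} was applied, and the second is a monomial as in \eqref{eq:newring}. This proves the claim.

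Finally we adjoin the coordinates of $\mathbf p$. They become functions $v(q)$ with $v(\mathbf q)=\mathbf p$. Since $K_\RR$ is real closed and its elements have constant signs, any Nash function of $v$ agrees on small $U_\RR$ with an element of $K_\RR$. By the claim, differentiation and substitution, the same is true of each $(\partial^\alpha f)\circ\mathbf n\circ v$ which occurs in the equations. The equations of the fibre are therefore elements of $K$ which vanish at $\mathbf q$, so they vanish identically on $U_\RR$. Thus $v(U_\RR)$ is a connected subset of the fibre containing infinitely many isolated points of it. This is a contradiction. \qed

\section{Necks}\label{sec:necks}

The energy of a map $h$ from a Riemann surface to $\RR^N$ is $E(h)=\frac12\int\rho(h)|dh|^2$. In conformal coordinates its Euler--Lagrange equation is
\begin{equation}\label{eq:harm}
\Delta h=Q(h):=\tfrac12\sum_i(h\cdot\partial_ih)\,\partial_ih-\tfrac14(dh\cdot dh)\,h .
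\end{equation}
We extend all formulas complex bilinearly.

On a cylinder with coordinates $(s,\theta)$, $\theta\in\RR/2\pi\mathbb Z$, let $\bar h$ be the mean of $h$ over $\theta$ and let $h^\circ=h-\bar h$. Let $|D|=(-\partial_\theta^2)^{1/2}$, and put
$$a=\tfrac12(|D|h-h_s^\circ),\qquad b=\tfrac12(|D|h+h_s^\circ),\qquad c=\bar h,\qquad e=\bar h_s .$$
Then \eqref{eq:harm} becomes
\begin{equation}\label{eq:ode}
a'=-|D|a-\tfrac12Q^\circ,\qquad b'=|D|b+\tfrac12Q^\circ,\qquad c'=e,\qquad e'=\bar Q .
\end{equation}
We measure $a$, $b$ and $dh$ in the algebra $H^{5/2}(S^1)$. There $Q$ is a polynomial in $(a,b,c,e)$ which is at least quadratic in $(a,b,e)$.

A \emph{neck} is a cylinder $[-8L,8L]\times S^1$. On it, $d=8L-|s|$ denotes the distance to the boundary.

\begin{prop}\label{prop:neck}
Let $\delta$ be small, depending on $R_0$. Suppose $|a_-|,|b_+|,|\kappa|<\delta$ and $|c_-|<R_0+1$. For large $L$ there is a unique solution of \eqref{eq:harm} on the neck with $\|dh(s)\|_{H^{5/2}}\le C_0\delta e^{-d/8}$ and
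$$a(-8L)=a_-,\qquad b(8L)=b_+,\qquad c(-8L)=c_-,\qquad e(0)=\kappa e^{-L}.$$
The map
$$\mathcal N(a_-,b_+,c_-,\kappa,L)=\big(b(-8L),\,a(8L),\,c(8L),\,E(h)\big)$$
extends to an admissible map. As $L\to\infty$ the solution converges to the unique pair of solutions on two half-cylinders which have this decay, the data $a_-,b_+,c_-$, and the same limit point at infinity.
\end{prop}

\begin{proof}
We solve a more general problem along a polygonal path from $-8L$ to $8L$ in the complex $s$-plane. The path is symmetric about $0$. It begins and ends with real segments of length $\ell$. In between it has segments with displacements $\beta_0,\dots,\beta_M,\beta_M,\dots,\beta_0$, so that $8L=\ell+\sum\beta_i$. On the two segments with index $i$, we multiply all terms on the right of \eqref{eq:ode}, other than $-|D|a$ and $|D|b$, by a parameter $\varepsilon_i\in\CC$. We do the same with the energy density. We assume that
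$$\re\beta_i\ge0,\qquad\sum\re\beta_i\le2,\qquad\sum|\beta_i|\max(1,|\varepsilon_i|)\le e^{\ell/16}.$$

Write the system in integral form, integrating $a$ and $c$ from the initial point, $b$ from the final point, and $e$ from the centre. On functions of mean zero, $e^{-\beta|D|}$ has norm at most $e^{-\re\beta}$ when $\re\beta\ge0$. We use the norm $\sup e^{d/8}|(a,b,e)|$, where $d$ is the distance to the nearer endpoint on the outer segments and $d=\ell$ on the others.

On a ball of radius $O(\delta)$ we have $|c-c_-|=O(\delta)$ and $Q=O(\delta^2e^{-d/4})$. The outer segments contribute $O(\delta^2e^{-d/8})$ to the integrals for $a$, $b$ and $e$. The inner ones contribute $O(\delta^2e^{-\ell/4+\ell/16})$. Differences are estimated in the same way. So for small $\delta$ the integral operator is a contraction, uniformly in all the parameters. The solution and its energy are bounded. They are holomorphic in the data, in the $\varepsilon_i$, and in the $\beta_i$ for $\re\beta_i>0$, and they are continuous up to $\re\beta_i=0$.

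If all $\varepsilon_i=1$ and the $\beta_i$ are real, this is the problem in the statement, so the output depends only on $L$. By the identity theorem the same is true for complex $\beta_i$. This defines a bounded holomorphic extension of $\mathcal N$ to $|\im L|<e^{\re L/4}$, for large $\re L$.

Now fix $L$ as in Lemma~\ref{lem:diff}, write $8L=\ell+\beta_0$, and take $\varepsilon_0=1$ and $\beta_1=\dots=\beta_M=16\pi i$. Since $e^{-16\pi i|D|}$ is the identity, a segment with $\varepsilon_i=0$ has no effect and can be deleted. Moreover $e^{-L}$ is invariant under $\sT$. Hence for $\varepsilon\in\{0,1\}^M$ the output $\mathcal N_\varepsilon$ equals $\mathcal N(L+2\pi i\sum_{i\ge1}\varepsilon_i)$, and so
$$(\sT-1)^M\mathcal N=\int_{[0,1]^M}\partial_{\varepsilon_1}\cdots\partial_{\varepsilon_M}\mathcal N_\varepsilon\,d\varepsilon .$$
The map $\mathcal N_\varepsilon$ is bounded on the polydisc $|\varepsilon_i|\le e^{\re L/3}/M$. Cauchy's estimate gives \eqref{eq:diff}, so $\mathcal N$ is admissible by Lemma~\ref{lem:diff}. The last statement follows from the uniform decay, and from the same contraction argument on two half-lines.
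\end{proof}

\section{Ends}\label{sec:ends}

Fix one end. We use parametrized surfaces
$$(s,\theta)\mapsto(s,\ \theta+\sigma(s,\theta),\ w(s,\theta)),\qquad s\ge s_0,$$
and write $y=(\sigma,w)$, with boundary value $y_0=(\sigma_0,w_0)$. We always take
$$\sigma=\chi(s-s_0)\,e^{-(s-s_0)|D|}\sigma_0,$$
where $\chi$ is a fixed cutoff function, equal to $1$ near $0$ and supported in $[0,1]$. The Gaussian area of such a surface is
$$\cW(y)=\int\omega(s)\,\cL(\theta,y,Dy)\,ds\,d\theta,\qquad\omega=e^{2s}\exp(-e^{2s}/4).$$
The area element $\cL$ is analytic and even in $y_s$, and
\begin{equation}\label{eq:Lexp}
\cL(\theta,0,Dy)=1+\sigma_\theta+\tfrac12|Dw|^2+O(|Dy|^3).
\end{equation}
Put $\beta=-\omega'/\omega=\frac12e^{2s}-2$. Integration by parts gives the Hardy inequality
\begin{equation}\label{eq:hardy}
\int\beta\omega|v|^2\le2\omega(s_0)\int_{s=s_0}|v|^2+4\int\beta^{-1}\omega|v_s|^2 .
\end{equation}

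\begin{prop}\label{prop:end}
Let $\eta>0$, and let $s_0$ be sufficiently large.
\begin{enumerate}
\item For $y_0$ near $(0,w_S(s_0))$ in $H^{7/2}$, there is a solution $y$ of $\phi=0$ with boundary value $y_0$. It is $C^1$-close to $(0,w_S)$ and depends analytically on $y_0$. The function $W(y_0)=\cW(y)$ and its gradient $\nabla W=-\omega(s_0)\cL_{y_s}|_{s=s_0}\in H^{5/2}$ are analytic.
\item The linearization of $\nabla W$ at $(0,w_S(s_0))$ is a pseudodifferential operator of order one. Its principal symbol is within $\eta\,\omega(s_0)|k|$ of $\omega(s_0)|k|\operatorname{diag}(0,I)$.
\item At any $y$ which is $C^1$-close to $(0,w_S)$, we have
$$d^2\cW(\dot y,\dot y)\ge\tfrac14\int\omega|D\dot w|^2-\eta\,\omega(s_0)\|\dot y_0\|_{H^{1/2}}^2 .$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal Y^0$ be the Banach algebra of functions with continuous Fourier coefficients and finite norm
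$$\|g\|^2=\sum_k(1+|k|)^3\sup_{s\ge s_0}|\hat g_k(s)|^2 .$$
Let $\mathcal Y^2$ be the space of $w$ for which $w,Dw,D^2w,\beta w_s\in\mathcal Y^0$. The extension operator defining $\sigma$ maps $H^{7/2}$ to $\mathcal Y^2$. The Euler--Lagrange expression
$$\partial_s\cL_{w_s}+\partial_\theta\cL_{w_\theta}-\beta\cL_{w_s}-\cL_w$$
is an analytic map from a neighbourhood of $(0,w_S)$ in $\mathcal Y^2$ to $\mathcal Y^0$, because $\cL_{w_s}$ vanishes when $y_s=0$. Since $w_S=O(e^{-2s})$, its linearization in $w$ has the form
$$\partial_s^2+\partial_\theta^2-\beta\partial_s+o(1)\cdot(D^2,\beta\partial_s)+O(1)\cdot(1,D)\qquad\text{as }s_0\to\infty,$$
with the coefficients measured in $\mathcal Y^0$.

Consider the model problem $w''-\beta w'-k^2w=g$ with $w(s_0)=0$ and $|g|\le1$. The maximum principle, with the barriers $k^{-2}$ and $\int_{s_0}^s\beta^{-1}$, gives a unique bounded solution. It satisfies $|w|\le\min(k^{-2},C/\beta(s_0))$. Boundedness forces
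$$w'=-\omega^{-1}\int_s^\infty\omega\,(g+k^2w).$$
Hence $\beta|w'|\le2$ and $|w''|\le4$, and $|kw'|\le C$ by interpolation. Also $|w|+|kw|+|w'|\le C\beta(s_0)^{-1/2}$.

It follows that for large $s_0$ the linearization, with zero boundary values, is an isomorphism onto $\mathcal Y^0$. The implicit function theorem now solves the equation for $w$. The $w$-directions span a complement to the tangent plane, so $\phi=0$. The first variation of $\cW$ then reduces to its boundary term, which proves (1).

Near $s=s_0$ the linearized pair $(\dot\sigma,\dot w)$ solves a triangular elliptic system with smooth coefficients, whose first equation is $\Delta\dot\sigma=0$. Its Dirichlet-to-Neumann operator is pseudodifferential. The symbol depends only on the Hessian of $\cL$ in $Dy$ along the boundary, so (2) follows from \eqref{eq:Lexp}.

Finally, for any $\eta'>0$, \eqref{eq:Lexp} bounds the Hessian of $\cL$ from below by $\frac12|D\dot w|^2-\eta'|D\dot\sigma|^2-C_{\eta'}|\dot y|^2$, provided $y$ is small in $C^1$. We have $\int\omega|D\dot\sigma|^2\le C\omega(s_0)\|\dot y_0\|^2_{H^{1/2}}$. For large $s_0$ the last term is absorbed using \eqref{eq:hardy}. This proves (3).
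\end{proof}

\section{Degenerating surfaces}\label{sec:degen}

We begin the proof of Theorem~\ref{thm:KL}, arguing by contradiction. If the theorem fails, then for each $\eta$ and $\Psi$ the set of counterexamples is non-empty. Sums of gauges are gauges, so these sets have the finite intersection property. We choose an ultrafilter which contains them all. In this section and the next, limits are taken along this ultrafilter, in place of passing to subsequences, and statements hold for almost all $M$.

The ends of $M$ converge smoothly to those of $S$, and $F(M)\to\Theta$. Taking $\Psi(r)=\sqrt r$ shows that $\epsilon=\epsilon(M)\to0$. We will reach a contradiction by finding one gauge for which the inequality holds for almost all $M$.

The model for the cores is a compact surface $\Sigma_0$, possibly disconnected. Its boundary consists of \emph{end circles} and $m$ pairs of \emph{neck circles}. It carries an analytic family of conformal structures $j_\bt$, for $\bt$ near $0$ in a Euclidean space. These structures are independent of $\bt$ near the boundary, and there are fixed cylindrical coordinates near the neck circles. Let $\Sigma_{\bt,L}$ be the surface obtained by attaching a neck $[-8L_j,8L_j]\times S^1$ to the $j$-th pair of circles.

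Below, $Z$ denotes a unit subcylinder of a neck, or one of the unit cylinders in $\Sigma_0$ adjacent to a neck. For the latter we set $d=0$.

\begin{prop}\label{prop:degen}
There is an $m$ such that for every $\delta>0$ we can choose a model with the following properties. The core of $M$ has a conformal parametrization $u:\Sigma_{\bt,L}\to\RR^N$, with $\bt\to0$ and $L_j\to\infty$. The maps $u$ converge to a solution $u_0$ of \eqref{eq:harm}, in $W^{1,4}(\Sigma_0)$ and smoothly over $\{s_0-1\le s\le s_0\}$. On each neck,
\begin{equation}\label{eq:udecay}
\|du\|_{L^4(Z)}\le\delta e^{-d/6}\qquad\text{and}\qquad e^{L_j}\bar u_s(0)\to0 .
\end{equation}
Moreover $u_0$ extends over each pair of half-cylinders as one of the limiting solutions in Proposition~\ref{prop:neck}.
\end{prop}

\begin{proof}
A conformal parametrization $u$ of the core has bounded Dirichlet energy, and satisfies
\begin{equation}\label{eq:tension}
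\Delta u-Q(u)=\tfrac12|du|^2\phi .
\end{equation}
Also $|\Delta u|=V|du|$, where $V=\frac12|\mathbf H||du|$. On any subdomain we have $\int V^2\le C(\epsilon^2+\int|du|^2)$. Apply the Calder\'on--Zygmund inequality to a cutoff of $u$, using $\|V\,du\|_{3/2}\le\|V\|_2\|du\|_6$ and $W^{1,3/2}\subset L^6$. This gives $\eta_0>0$ such that
\begin{equation}\label{eq:epsreg}
\|du\|_{W^{1,3/2}(D_{1/2})}\le C\|du\|_{L^2(D_1)}\qquad\text{whenever}\quad\int_{D_1}|du|^2\le\eta_0 .
\end{equation}
Where this applies, $u$ converges in $W^{1,4}$, and the limit is a smooth solution of \eqref{eq:harm}.

Double the core across its boundary. Add a bounded, symmetric set of marked points which makes the double stable, including four points in the double of each annulus $\{s_0-2< s\le s_0\}$. Take the limit in the Deligne--Mumford compactification. The annuli converge smoothly, and because of their marked points they embed in the limit. In particular no node lies on the boundary.

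Suppose that energy more than $\eta_0$ concentrates at a smooth point of the limit, or on a unit cylinder whose distance from the boundary of a degenerating annulus tends to infinity. We then add marked points so that this region survives as a new component. This is the usual bubble tree construction~\cite{Par,ChL}: at a concentration point one rescales a smallest disc of energy $\eta_0/2$. By \eqref{eq:epsreg}, the bubbles retain a definite amount of energy on disjoint regions, so the process stops. We may take $\eta_0$ as small as we like.

The stable curves near the limit are parametrized by the plumbing construction \cite[Chapter XI]{ACG}, compatibly with the reflection~\cite{Liu}. The arguments of the plumbing parameters converge, and we absorb them in $\bt$. This gives the model and the convergence on $\Sigma_0$. Every unit cylinder in a neck now has small energy.

On a neck, let $A(s)=\int_{[-s,s]\times S^1}|du|^2$. By conformality,
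$$A(s)=2\int|u_\theta|^2\le2\int du\cdot du^\circ .$$
Integrate by parts. By Wirtinger's inequality the boundary terms are at most $A'(s)$. By \eqref{eq:epsreg} and the smallness of $V$ on unit cylinders, the term $2\int|\Delta u||u^\circ|$ is at most $\frac1{100}A(s+1)$. So $A(s)\le A'(s)+\frac1{100}A(s+1)$. Integrating over $[s,s+1]$ gives
$$A(s)\le\tfrac{101}{200}A(s+2)\le e^{-2/3}A(s+2).$$
With \eqref{eq:epsreg}, we obtain $\|du\|_{W^{1,3/2}(Z)}\le Ce^{-d/6}$. Moving the neck circles a fixed distance into the necks makes the constant as small as we like, which gives \eqref{eq:udecay}. The same decay shows that the limits on the two half-cylinders tend to the same point. By elliptic regularity their differentials decay in $H^{5/2}(S^1)$, so the uniqueness in Proposition~\ref{prop:neck} applies to them.
\end{proof}

\section{The gradient inequality}\label{sec:KL}

We continue in the setting of Section~\ref{sec:degen}. Constants $c_0,C_0$ depend only on the ends, on $s_0$ and on $m$. Constants $C$ may also depend on $\delta$ and on the model. No constant depends on $M$ or on the $L_j$.

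\subsection{Configurations}
Parametrize each end circle so that $u_0=(s_0,\theta,w_S(s_0,\theta))$ there. A \emph{configuration} is a continuous map $h:\Sigma_{\bt,L}\to\RR^N$, together with a map $y$ on each end as in Section~\ref{sec:ends}, such that $h=(s_0,\theta+\sigma_0,w_0)$ on the end circles. We denote it simply by $h$, and set
$$\cE(h)=E(h)+\sum_{\rm ends}\cW(y).$$
Each $M$ defines a configuration $u$, with $w(s,\theta)=w_M(s,\theta+\sigma)$, and $\cE(u)=F(M)$.

We make the matching condition linear as follows. On the \emph{collar} $u_0^{-1}\{s_0-1\le s\le s_0\}$ we write $h(z)=\mathcal T_z(\mathbf h(z))$. Here $\mathcal T_z$ is analytic near $0\in\RR^N$ and smooth in $z$, with $\mathcal T_z(0)=u_0(z)$ and $d\mathcal T_z(0)=I$. It is affine in the coordinates $(s,\vartheta,w)$ when $z$ is on an end circle, and it is a translation when $z$ is near the inner edge of the collar. Such a family is obtained with a cutoff function. Differences, segments and derivatives of configurations refer to this linear structure.

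We only consider configurations which are close to the limit in $W^{1,4}(\Sigma_0)$, and in $C^1$ on the collars and ends, and which satisfy
\begin{equation}\label{eq:hdecay}
\|dh\|_{L^4(Z)}\le C_0\delta e^{-d/8}.
\end{equation}
For a variation $v$, with components $\dot y=(\dot\sigma,\dot w)$ on the ends, put
$$[v]^2=\int_{\Sigma_{\bt,L}}|dv|^2+\sum_{\rm ends}\int\omega|D\dot w|^2,\qquad\|v\|=[v]+\|v\|_{L^2(\Sigma_0)}.$$
Let $|\bar v|$ be the sum of the norms of the means of $v$ over all the neck circles. Then
\begin{equation}\label{eq:L4}
\|v\|_{L^4(Z)}\le C_0\big(|\bar v|+(1+d)[v]\big).
\end{equation}
From \eqref{eq:hardy}, \eqref{eq:hdecay} and \eqref{eq:L4} we obtain
\begin{equation}\label{eq:upper}
|d^2\cE(v,v')|\le C\|v\|\|v'\|,\qquad|d\cE(u)v|\le C\epsilon\|v\| .
\end{equation}
For the second bound we use that, at a conformal map, energy and area have the same first variation. So $d\cE(u)v$ is the first variation of $F$ at the smooth surface $M$.

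We also need a lower bound. Let $\rho_0=e^{-R_0^2/4}$, so that $\omega(s_0)=\rho_0R_0^2$. For small $\delta$ we have $\rho(h)\ge\rho_0/2$. The integrand of $d^2E(v,v)$ is therefore at least $\frac14\rho_0|dv|^2-C_0|dh|^2|v|^2$, with a further term $-C|v|^2$ on the collars. Each collar is conformally close to a unit cylinder. Hence
$$\omega(s_0)\|\dot y_0\|_{H^{1/2}}^2\le C_*\rho_0\|v\|^2_{H^1(\text{collar})},$$
with $C_*$ independent of $s_0$. We choose $s_0$ so that Proposition~\ref{prop:end} holds for some $\eta<\min(\frac1{10},\frac1{8C_*})$. This is the choice of $s_0$ in Theorem~\ref{thm:KL}.

Let $\Sigma_0'$ be $\Sigma_0$ with the unit cylinders adjacent to the necks removed. Using Proposition~\ref{prop:end}(3), \eqref{eq:hdecay} and \eqref{eq:L4}, we obtain for small $\delta$
$$d^2\cE(v,v)\ge2c_0[v]^2-C\|v\|^2_{L^4(\Sigma_0')}-C_0\delta^2|\bar v|^2 .$$
By Rellich's theorem there are finitely many linearly independent smooth functions $\psi_i$, compactly supported in the interior of $\Sigma_0'$, with the following property. If $\Pi v=(\int v\cdot\psi_i)_i$ vanishes, then $C\|v\|^2_{L^4(\Sigma'_0)}\le c_0[v]^2$. For such $v$ we have
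\begin{equation}\label{eq:lower}
d^2\cE(v,v)\ge c_0[v]^2-C_0\delta^2|\bar v|^2,\qquad\|v\|\le C([v]+|\bar v|).
\end{equation}

\subsection{Constrained solutions}
We call $h$ a \emph{constrained solution} if $d\cE(h)v=0$ for all $v$ such that $\Pi v=0$ and $\int\rho(h)v\,d\theta=0$ on every neck circle. The \emph{coordinates} of a configuration are $\bt$ and $L$, together with
$$\xi=\Pi h,\qquad c_j=\bar h(-8L_j),\qquad\kappa_j=e^{L_j}\bar h_s(0),$$
where the last two are taken on the $j$-th neck. We prescribe $\kappa_j$, rather than the position of the far end of the neck, to prevent $h$ from following a geodesic along the neck.

\begin{lemma}\label{lem:stab}
Let $\delta$ be sufficiently small. If a constrained solution $h$ has the same coordinates as $u$, then $\|u-h\|\le C\epsilon$.
\end{lemma}

\begin{proof}
Let $v=u-h$. On each neck $\bar v(-8L_j)=0$ and $\bar v_s(0)=0$, so $|\bar v(8L_j)|\le\int d\,|\Delta v|$. By \eqref{eq:tension} and \eqref{eq:hdecay},
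$$\|\Delta v\|_{L^1(Z)}\le e^{-d/8}\Big(C_0\delta\big(\|dv\|_{L^2(Z)}+\|v\|_{L^4(Z)}\big)+C\epsilon\Big).$$
Summing over $Z$ and using \eqref{eq:L4}, we find for small $\delta$ that
$$|\bar v|\le C_0\delta[v]+C\epsilon .$$
Let $\beta_i$ be the mean of $v$ over the $i$-th neck circle with weight $\rho(h)$. This weight oscillates by $O(\delta)$ on the circle, so $|\beta_i|$ satisfies the same bound as $|\bar v|$.

Let $\chi_i$ be a standard cutoff function, equal to $1$ on that circle and supported in the two adjacent unit cylinders. Put $v'=v-\sum\beta_i\chi_i$. Then $d\cE(h)v'=0$, and so
$$\int_0^1d^2\cE_{h+tv}(v,v')\,dt=d\cE(u)v'\le C\epsilon\big([v]+\epsilon\big).$$
We have $|d^2\cE(v,\beta_i\chi_i)|\le C_0|\beta_i|([v]+|\bar v|)$. Together with \eqref{eq:lower}, this gives
$$c_0[v]^2\le C_0\delta[v]^2+C\epsilon([v]+\epsilon).$$
The lemma follows once $C_0\delta<c_0/2$.
\end{proof}

We now fix $\delta$, the model and $\Pi$.

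\begin{prop}\label{prop:family}
For $x=(\bt,\xi,c,\kappa)$ near its limiting value, and all large $L_1,\dots,L_m$, there is a constrained solution $h(x,L)$ with these coordinates. Its restriction to $\Sigma_0$, as an element of $H^4$, and the function $f(x,L)=\cE(h(x,L))$ are admissible. The functional $d\cE(h)v$ depends only on $v|_{\Sigma_0}$.
\end{prop}

\begin{proof}
We solve for a map $h\in H^4(\Sigma_0)$, with $|h|=R_0$ on the end circles, and for multipliers $\lambda_i$. The equations are as follows.
\begin{enumerate}
\item In $\Sigma_0$, the gradient of $E$ equals $\sum\lambda_i\psi_i$, and $\Pi h=\xi$.
\item On each end circle, the boundary term of $dE(h)$ cancels $\nabla W(y_0)$.
\item For the $j$-th neck, compute $a$, $b$ and $\bar h$ on its two circles from the Cauchy data of $h$. Then $\bar h(-8L_j)=c_j$, and $\big(b(-8L_j),a(8L_j),\bar h(8L_j)\big)$ equals the first three components of $\mathcal N\big(a(-8L_j),b(8L_j),c_j,\kappa_j,L_j\big)$.
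\end{enumerate}
Given a solution, we extend it by Propositions~\ref{prop:neck} and~\ref{prop:end}. The result is continuous, and $h_s$ jumps by a constant vector across each neck circle. So it is a constrained solution, and $d\cE(h)$ is supported on $\Sigma_0$.

The equations define an admissible map, with values in $H^2(\Sigma_0)$, in $H^{5/2}$ of the boundary, and in a finite dimensional space. In the limit $L=\infty$ they are solved by $(h,\lambda)=(u_0,0)$. We claim that the linearization there in $(h,\lambda)$ is invertible.

Modulo compact operators, the interior operator is a positive multiple of $\Delta$. So the index is that of the boundary operator acting on harmonic functions. On a neck circle, the incoming components $a(-8L_j)$ and $b(8L_j)$ of a harmonic function are given by smoothing operators. The outgoing components are given by $|D|$, modulo smoothing operators. On an end circle, Proposition~\ref{prop:end}(2) shows that the symbol is a positive multiple of a matrix close to $|k|\,(I+\operatorname{diag}(0,I))$. The boundary operator is therefore elliptic, with symbol of positive real part, and the index is zero.

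An element of the kernel extends, by the linearized neck and end solutions, to a variation $v$ on the surface with $L=\infty$. It solves the linearized constrained equation, with $\Pi v=0$ and with mean zero on the first circle of each pair. Its differential decays exponentially on the half-cylinders, and it has the same limit on the two sides of each node. The proof of Lemma~\ref{lem:stab} applies to $v$, with $\epsilon=0$ and with the Hessian at $u_0$. It gives $v=0$, and then the multipliers vanish too. This proves the claim.

Compose the equations with the inverse of the linearization. For $x$ near its limiting value and $\re L_j$ large, we obtain a fixed point problem as in Lemma~\ref{lem:closure}(3). So $h|_{\Sigma_0}$ is admissible. The function $f$ is the sum of the energy on $\Sigma_0$, the functions $W$, and the last components of the maps $\mathcal N$. It is admissible by Lemma~\ref{lem:closure}(2).
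\end{proof}

\subsection{Proof of Theorem~\ref{thm:KL}}
By Proposition~\ref{prop:degen}, the coordinates $(x,L)$ of $u$ lie in the domain of $f$ for almost all $M$. Let $h=h(x,L)$. Lemma~\ref{lem:stab} and \eqref{eq:upper} give
\begin{equation}\label{eq:compare}
|f(x,L)-F(M)|\le C\epsilon^2,\qquad|d\cE(h)v|\le C\epsilon\|v\|_{H^1(\Sigma_0)} .
\end{equation}
In the second bound we cut $v$ off near $\Sigma_0$, using the last statement of Proposition~\ref{prop:family}.

A derivative of $f$ is the sum of two terms. The first is $d\cE(h)$ applied to the derivative of $h$. It is $O(\epsilon)$ for the $x$-derivatives, and $O(\epsilon e^{-L_j/2})$ for $\partial_{L_j}$ by \eqref{eq:dL}.

The second term is the variation of $E(h)$ with the conformal structure. This pairs the Hopf differential of $h$ with a bounded tensor. The tensor is supported in $\Sigma_0$ for $\partial_\bt$, and on the central unit cylinder of the $j$-th neck for $\partial_{L_j}$. The Hopf differential of $u$ vanishes, and $\|u-h\|\le C\epsilon$. So this term is $O(\epsilon)$ for $\partial_\bt$, and $O(\epsilon e^{-L_j})$ for $\partial_{L_j}$ by \eqref{eq:hdecay}. In the variables $(x,1/L_1,\dots,1/L_m)$ we conclude that
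$$|\nabla f|\le C\epsilon .$$

In these variables $f$ is defined on a bounded open set, and by Theorem~\ref{thm:def} it is definable. Kurdyka's theorem \cite[Theorem 1]{Kur} says that for a positive, differentiable, definable function $\tilde f$ on a bounded open set, there is an increasing definable $C^1$ function $\Psi_1>0$ such that $|\nabla(\Psi_1\circ\tilde f)|\ge1$ wherever $\tilde f$ is small. We apply it to $\tilde f=f-\Theta$, on the set where this is positive. Since $\Psi_1'$ is monotone and integrable near $0$, we may replace $\Psi_1$ by a gauge.

Let $r=F(M)-\Theta$. If $r\le2C\epsilon^2$, with $C$ as in \eqref{eq:compare}, then the desired inequality holds for a multiple of the gauge $\sqrt r$. Otherwise $r/2\le f-\Theta\le2r$, and so $1\le C\epsilon\,\Psi_1'(r/2)$. Hence the inequality holds for almost all $M$ with the gauge $\Psi(r)=C'(\sqrt r+\Psi_1(r/2))$. This contradicts the choice of the ultrafilter. \qed

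\section{Uniqueness of tangent flows}\label{sec:flow}

Let $S$ be the given tangent flow, with $\mu_{\tau_k}\to\mu_S$, and let $s_0$ be large. We first show that while the flow stays close to $S$, its ends are graphical on an exponentially growing region.

\begin{lemma}\label{lem:graph}
For each $\eta>0$ there is $\eta'>0$ with the following property. Suppose that $\tau_0\ge1/\eta'$ and that $\dist(\mu_\tau,\mu_S)\le\eta'$ for $\tau\in[\tau_0,\tau_1]$. Then for these $\tau$, the part of $M_\tau$ in
$$s_0-2\le s\le s(\tau):=s_0+1+\tfrac12(\tau-\tau_0)$$
consists of one graph $w$ for each end of $S$, with $|D^j(w-w_S)|\le\eta$ for $j\le1/\eta$.
\end{lemma}

\begin{proof}
For each $\tau'$ consider the mean curvature flow $\cM^{\tau'}(t)=\sqrt{-t}\,M_{\tau'-\log(-t)}$. Suppose that $\tau'\to\infty$ and $\mu_{\tau'}\to\mu_S$. By \eqref{eq:basic}, these flows converge as measures to $\sqrt{-t}\,S$, locally uniformly in $t<0$.

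The limit is smooth and has multiplicity one near the set
$$\{s_0-3\le\log|x|\le s_0+2,\ -1\le t\le0\}.$$
So the Gaussian density ratios of $\cM^{\tau'}$ centred in this set are close to at most $1$ at a fixed small scale. By monotonicity the same holds at all smaller scales. White's regularity theorem~\cite{Whi} gives uniform curvature bounds, so the convergence is smooth on this set, uniformly up to $t=0$.

It follows that, for small $\eta'$, all the flows $\cM^{\tau'}$ with $\tau'\in[\tau_0,\tau_1]$ are as close as we like to $\sqrt{-t}\,S$ there. Given $(s,\tau)$ as in the statement, choose $\tau'\in[\tau_0,\tau]$ so that $s-\frac12(\tau-\tau')\in[s_0-2,s_0+1]$. The result follows, since the graph function $w$ is invariant under scaling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in $\RR^N$]
In the situation of Lemma~\ref{lem:graph}, define $\tilde M_\tau$ by interpolating from $M_\tau$ to $S$ on $s(\tau)-1\le s\le s(\tau)$, and using the ends of $S$ beyond this. The area ratio bounds control the Gaussian tails. So with $b(\tau)=Ce^{-(\tau-\tau_0)/2}$ we have
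$$|F(\tilde M_\tau)-\Theta-G|\le b^2,\qquad\epsilon(\tilde M_\tau)\le\epsilon+b,$$
where $\epsilon=\epsilon(M_\tau)$.

The core of $\tilde M_\tau$ is a subsurface of a fixed closed surface, with a fixed number of boundary circles, so its Betti numbers are bounded. We apply Theorem~\ref{thm:KL} to the orientation double cover, listing each end twice. This fixes $\eta'$ and a gauge $\Psi$ such that
$$\Psi'\big(F(\tilde M_\tau)-\Theta\big)\,\epsilon(\tilde M_\tau)\ge1$$
whenever $F(\tilde M_\tau)-\Theta$ is positive and small.

Let $A$ be large, and let $\tau_0=\tau_k$ with $k$ large depending on $A$. By \eqref{eq:basic}, $\dist(\mu_\tau,\mu_S)\le\eta'/4$ on $[\tau_0,\tau_0+A]$. Let $\tau_1\le\infty$ be maximal such that this distance is at most $\eta'$ on $[\tau_0,\tau_1)$, and let $\tau\in[\tau_0+A,\tau_1)$.

If $G\ge2b^2$ and $\epsilon\ge b$, then $1\le2\epsilon\,\Psi'(G/2)$, and so
$$\epsilon\le2\epsilon^2\Psi'(G/2)\le-8\big(\Psi(G/2)\big)'.$$
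If $G<2b^2$, then
$$\epsilon\le\epsilon^2/\sqrt G+\sqrt G\le-4(\sqrt G)'+2b .$$
In the remaining case $\epsilon<b$. Integrating, we obtain
$$\int_{\tau_0+A}^{\tau_1}\epsilon\,d\tau\le8\Psi\big(G(\tau_0)/2\big)+4\sqrt{G(\tau_0)}+Ce^{-A/2}.$$
For $A$ and then $k$ large, \eqref{eq:basic} now gives $\dist(\mu_\tau,\mu_S)\le\eta'/2$ on $[\tau_0,\tau_1)$. Hence $\tau_1=\infty$ and $\int^\infty\epsilon\,d\tau<\infty$. By \eqref{eq:basic} again $\mu_\tau$ converges, and the limit must be $\mu_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:final}]
Lemma~\ref{lem:graph} now applies for every $\eta$, with $\tau_1=\infty$ and $\tau_0$ large. For the original flow it covers a region $R_0\sqrt{-t}\le|x|\le r(\eta)$. So $\cM(t)$ converges smoothly, on a punctured ball, to a graph over $\mathcal C$. The scale invariant $C^k$ norms of this graph tend to zero at the origin. This proves the first statement. Over a plane in $\mathcal C$, such a graph extends as a $C^1$ disc.

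If all singular points are of this type, then they are isolated, and hence finite in number. Adding the centres of the discs gives a closed $C^1$-immersed surface. The flow can be started from it by Wang's theorem~\cite{Wan}, as in~\cite{LSS}.
\end{proof}

\section{The flow in a Riemannian manifold}\label{sec:riem}

Finally, let the ambient space be a compact Riemannian manifold, and embed it isometrically in $\RR^N$. The flow becomes a mean curvature flow in $\RR^N$ with a bounded forcing term, as in \cite[Section 4]{Whi}. The rescaled flow has normal velocity $\phi+\nu$, where $|\nu|\le Ce^{-\tau/2}$. The area ratios are still bounded, and
$$\frac d{d\tau}\int\varphi\,d\mu_\tau=\int(D\varphi-\varphi\phi)\cdot(\phi+\nu)\,d\mu_\tau .$$
It follows that \eqref{eq:basic} holds with $G=F(M_\tau)-\Theta+Ce^{-\tau}$, for a suitable $C$.

White's theorem applies to flows with such a forcing term, so Lemma~\ref{lem:graph} is unchanged. Theorem~\ref{thm:KL} is a statement about individual surfaces in $\RR^N$, and does not involve the ambient manifold. These are the only ingredients of the proof in Section~\ref{sec:flow}, so Theorem~\ref{thm:main} holds in this setting as well. \qed

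\end{document}
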